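# Global analytic hypoellipticity without rigidity, and a counterexample to the global Treves conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tartakoff proved global analytic hypoellipticity for second order operators built from rigid vector fields on a torus. We extend his theorem to all compact manifolds and all orders, replacing rigidity by a Poisson bracket condition that requires no symmetry. We then prove a dynamical necessary condition, which shows that our hypothesis is exact in two natural families. Finally, we construct a Hörmander sum of squares that is not globally analytic hypoelliptic although all its bicharacteristic leaves are circles. This disproves the global Treves conjecture, also on tori.

## 1. Introduction

Throughout, $M$ is a compact real analytic manifold without boundary, analytically embedded in some $\mathbb R^D$ and given the induced metric. Let $X_1,\dots,X_r$ be real analytic vector fields with real coefficients. Put $\sigma_j(y,\xi)=\xi(X_j(y))$, and let $\Sigma\subset T^*M\setminus0$ be the common zero set of the $\sigma_j$. An operator $P$ is *globally analytic hypoelliptic* (GAH) if $u\in\mathcal D'(M)$ and $Pu\in C^\omega(M)$ imply $u\in C^\omega(M)$. Unmarked norms are $L^2$ norms.

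### 1.1 Previous results

Tartakoff [T, Theorem 1] considers fields on a product of tori $\mathbb T^m_x\times\mathbb T^n_t$ that are *rigid* (independent of $t$) and whose $x$-components span. He proves that $P=\sum a_{jk}X_jX_k+\sum b_jX_j+c$, with analytic coefficients, is GAH provided
$$\sum\|X_jv\|^2+\|v\|^2\le C\big(|\mathrm{Re}(Pv,v)|+\|v\|_{H^{-1}}^2\big).\tag{1}$$
This extended a theorem of Cordaro and Himonas [CH]. Related results assume a group of symmetries (Christ [C1]) or a global transversal vector field with good commutators (Derridj–Tartakoff [DT]). The most recent extensions I know are those of Bove–Chinni [BC] and Braun Rodrigues–Chinni [BRC]. They treat operators on tori that are invariant under some translations and whose coefficients satisfy certain inequalities.

Global analytic regularity can fail: see Christ [C2], and the periodic Métivier operator in [Tr, BC]. Treves [Tr] conjectured that a Hörmander sum of squares is GAH exactly when the bicharacteristic leaves of the Poisson strata of $\Sigma$ are relatively compact in $T^*M$. Likewise, [BC] and [BRC] surmise that failure requires a noncompact leaf lying along the cotangent fibres.

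Treves's *local* conjecture was disproved by Albano, Bove and Mughetti [ABM], but the periodic version of their example is GAH [Ch]. To my knowledge the global conjecture has remained open.

### 1.2 New results

A *symbol of degree $d$* is a real-valued analytic function on $T^*M$ that is a homogeneous polynomial of degree $d$ on each fibre. We replace rigidity by the following condition.

> **(Q)** There is a symbol $q$ of degree $d\ge1$, with no zero on $\Sigma$, such that $\{q,\sigma_j\}=\sum_k\alpha_{jk}\sigma_k$ for all $j$, where the $\alpha_{jk}$ are symbols of degree $d-1$.

For a word $I=(i_1,\dots,i_k)$ write $X^I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$, with $X^\emptyset=1$. Put
$$\|v\|_{X,m}^2=\sum_{|I|\le m}\|X^Iv\|^2,\qquad \|g\|_{X,-m}=\sup\{|(g,\varphi)|:\varphi\in C^\infty,\ \|\varphi\|_{X,m}\le1\}.$$

**Theorem 1.** *Assume (Q). Let $m,m'\ge0$ be integers and let $P=\sum_{|I|\le m+m'}a_IX^I$ have complex analytic coefficients. If*
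$$\|v\|_{X,m}\le C\big(\|Pv\|_{X,-m'}+\|v\|_{H^{-1}}\big),\qquad v\in C^\infty(M),\tag{2}$$
*then $P$ is GAH.*

Estimate (1) implies (2) with $m=m'=1$. Tartakoff's theorem is therefore the case $q=|\tau|^2$, $\alpha_{jk}=0$, where $\tau$ is dual to $t$. Every Hörmander sum of squares satisfies (1), and the case $m'=0$ covers maximal estimates of any order. Section 4.1 gives an example satisfying (Q) for which no transversal symmetries or good commutator vector fields exist.

For the converse, let $V$ be a nowhere vanishing analytic vector field on a compact analytic manifold $N$. Its flow $\Phi_\theta$ lifts to a flow $\widehat\Phi_\theta$ on $T^*N$, which preserves $V^\perp=\{\xi:\xi(V)=0\}$. Let $Y_1,\dots,Y_p$ be analytic fields that span $TN$ together with $V$.

We say that a system $X_1,\dots,X_r$ on $M$ *contains the flow $(N,V)$* if:

- it satisfies Hörmander's bracket condition on $M$;
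- an open subset of $M$ is analytically identified with $N\times\{x\in\mathbb R^l:|x|<\epsilon\}$, where $l\ge1$;
- on that subset, modulo fields with coefficients $O(|x|^2)$, the list $X_1,\dots,X_r$ consists of $V$, the $\partial_{x_i}$, the $x_iY_k$, and possibly some zeros.

The basic example is the following operator of Baouendi–Goulaouic type on $\mathbb T_x\times N$:
$$L_V=\partial_x^2+V^2+\sin^2x\sum_kY_k^2 .$$

**Theorem 2.** *Let the system contain the flow $(N,V)$, and let $L=\sum X_j^2+\sum b_jX_j+c$ with complex analytic $b_j,c$. If $L$ is GAH, then*
$$\sup\{|\widehat\Phi_\theta\xi|:\ \theta\in\mathbb R,\ \xi\in V^\perp,\ |\xi|=1\}<\infty.\tag{3}$$

For $L_V$ this proves the necessity half of Treves's conjecture, in a uniform form. It also shows that Theorem 1 is sharp in the following families.

**Corollary 3.**

(a) *Suppose all orbits of $V$ are closed. Then $L_V$ is GAH $\iff$ (Q) holds $\iff$ the least periods of $V$ are bounded.*

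(b) *On $\mathbb T^3$ let $L=\partial_x^2+(\partial_\theta+b(\theta,t)\partial_t)^2+\sin^2x\,\partial_t^2$, with $b$ real analytic. Let $g$ be the return map of $\partial_\theta+b\partial_t$ to the circle $\theta=0$. If its rotation number is Diophantine, then (Q) holds and $L$ is GAH. If its rotation number is rational with denominator $k$, then $L$ is GAH $\iff$ (Q) holds $\iff g^k=\mathrm{id}$. For $b=\alpha+\sin t$, the operator $L$ is GAH exactly when $|\alpha|>1$.*

The uniformity in (3) makes the sufficiency half of the conjecture fail.

**Theorem 4.** *On a compact $6$-manifold, and on every torus $\mathbb T^n$ with $n\ge9$, there is a sum of squares $L$ of analytic vector fields such that:*

1. *the fields and their first brackets span at every point;*
2. *$\Sigma$ is an analytic manifold on which the symplectic form has a one-dimensional kernel, so the Poisson strata are the components of $\Sigma$;*
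3. *every bicharacteristic leaf is a circle, nowhere tangent to the cotangent fibres;*
4. *$L$ is not GAH.*

I do not claim that Theorem 1 contains the theorems of [C1], [BC] or [BRC], whose hypotheses are of different kinds. I also do not know whether (3) is sufficient for $L_V$ to be GAH.

Besides standard elliptic theory, the proofs use two facts about operators $L=\sum X_j^2+\sum b_jX_j+c$ satisfying the bracket condition.

- **Hörmander [H].** For some $\epsilon>0$, $Lu\in H^s$ implies $u\in H^{s+\epsilon}$, with the corresponding estimate.
- **Rothschild–Stein [RS].** For smooth $v$ supported in a fixed compact set, $\sum\|X_iX_jv\|\le C(\|\sum X_j^2v\|+\|v\|)$.

## 2. Proof of Theorem 1

We follow the commutator method of [T], with powers of an elliptic operator in place of powers of $\partial_t$.

### 2.1 Intertwining

Replace $q$ by $q^2+(\sum\sigma_j^2)^d$. This preserves (Q), so we may assume that $d$ is even and that $q>0$ off the zero section.

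Using the Levi-Civita connection, every symbol is the principal symbol of an analytic differential operator. Choose a formally self-adjoint $Q$ with principal symbol $q$. By (Q),
$$[Q,X_j]=\sum_kA_{jk}X_k+A_{j0},$$
where the $A_{jk}$ are analytic differential operators of order at most $d-1$. By induction, $[Q,X^I]=\sum_{|J|\le|I|}A_{IJ}X^J$ with $A_{IJ}$ of order at most $d-1$.

Let $W$ and $W'$ be the columns $(X^I)_{|I|\le m}$ and $(X^I)_{|I|\le m'}$. Then
$$WQ=Q_1W,\qquad QW'^*=W'^*Q_2,\tag{4}$$
where $Q_1,Q_2$ are square matrices of analytic differential operators with principal symbol $q\cdot\mathrm{Id}$. Since $X_j+X_j^*$ is a function, we can write $P=W'^*aW$ for an analytic matrix function $a$. Note that $\|W'^*F\|_{X,-m'}\le\|F\|$ and $\|g\|_{X,-m'}\le\|g\|$.

Add the same large constant to $Q,Q_1,Q_2$. By Gårding's inequality, each of them then satisfies $\mathrm{Re}(RU,U)\ge\|U\|^2$. Hence $R$ and $1+\varepsilon R$ are invertible on distributions for $\varepsilon>0$. Moreover, $(1+\varepsilon R)^{-1}$ is an $L^2$ contraction tending strongly to $1$ as $\varepsilon\to0$. The relations (4) pass to these inverses.

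In particular, (2) extends to every distribution $v$ with $Wv\in L^2$: apply it to $(1+\varepsilon Q)^{-k}v$ with $k$ large, and let $\varepsilon\to0$.

### 2.2 Smoothness

Let $Pu=f$ be analytic. For $k\in\mathbb Z$ put $b_k=Q_2^kaQ_1^{-k}$. Then $b_k-a$ is a pseudodifferential operator of order $-1$, and
$$Q^kP=W'^*b_kWQ^k,\qquad b_{k+1}Q_1=Q_2b_k.$$

Suppose $WQ^ku\in L^2$, which holds for very negative $k$. Put $v_\varepsilon=(1+\varepsilon Q)^{-1}Q^{k+1}u$. Then $Wv_\varepsilon$ lies in $L^2$ and is bounded in $H^{-d}$ uniformly in $\varepsilon$. The identities above give
$$(1+\varepsilon Q)^{-1}Q^{k+1}f=W'^*\big[b_k+(1+\varepsilon Q_2)^{-1}(b_{k+1}-b_k)\big]Wv_\varepsilon .$$
The bracket differs from $a$ by an operator that is bounded from $H^{-1}$ to $L^2$ uniformly in $\varepsilon$. By (2) and interpolation,
$$\|Wv_\varepsilon\|\le C(1+\|Wv_\varepsilon\|_{H^{-1}})\le\tfrac12\|Wv_\varepsilon\|+C'.$$
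Thus $WQ^{k+1}u\in L^2$. By induction, $u$ is smooth.

### 2.3 Iterates and commutators

Cover $M$ by finitely many analytic coordinate balls $B_1$ whose coordinates extend to a neighbourhood of the closed concentric ball of radius $3$. The first lemma is a form of the Kotake–Narasimhan inequality [KN].

**Lemma 5.** *Let $R$ be $Q$ or $Q_1$. There is $C$ such that, for smooth $U$, $j\ge1$, $\mu\ge Cj$ and $|\alpha|\le jd$,*
$$\mu^{-|\alpha|}\|\partial^\alpha U\|_{B_1}\le C^j\max_{0\le i\le j}\mu^{-id}\|R^iU\|.$$

*Proof.* Apply the interior elliptic estimate on balls of radius comparable to $1/\mu$ and sum. For $|\beta|\le d$ and $1\le\rho\le2$ this gives
$$\mu^{-|\beta|}\|\partial^\beta v\|_{B_\rho}\le C\big(\mu^{-d}\|Rv\|_{B_{\rho+1/\mu}}+\|v\|_{B_{\rho+1/\mu}}\big).\tag{5}$$
Let $S(k,\rho)$ be the maximum of $\mu^{-|\alpha|-id}\|\partial^\alpha R^iU\|_{B_\rho}$ over $|\alpha|\le k$ and $|\alpha|+id\le jd$.

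For such a pair with $|\alpha|=k\ge1$, write $\alpha=\beta+\gamma$ with $|\beta|=\min(k,d)$. Apply (5) to $v=\partial^\gamma R^iU$. We have
$$Rv=\partial^\gamma R^{i+1}U+[R,\partial^\gamma]R^iU,\qquad |\gamma|+(i+1)d\le jd.$$
The commutator vanishes if $\gamma=0$. Otherwise, Leibniz's rule and the analyticity of the coefficients bound its normalised contribution by $\sum_{h\ge1}(Ck/\mu)^hS(k-1,\rho+1/\mu)$.

Hence $S(k,\rho)\le CS(k-1,\rho+1/\mu)$ when $\mu/j$ is large. Iterate this $jd$ times. ∎

Define $a_0=a$ and $a_{j+1}=Q_2a_j-a_jQ_1$.

**Lemma 6.** *There is $C$ such that, for smooth $U$, $j\ge1$ and $\mu\ge Cj$,*
$$\mu^{-jd}\|a_jU\|\le(Cj/\mu)^j\max_{0\le i\le j}\mu^{-id}\|Q_1^iU\|.$$

*Proof.* Since $Q_1$ and $Q_2$ have the same scalar principal symbol, $a_j$ has order at most $j(d-1)$. It is also a signed sum of $2^j$ operators of the form $Q_2^iaQ_1^{j-i}$.

Cauchy's inequalities on $j$ nested polydiscs give $|a_jU(z_0)|\le C^jj^{jd}\sup|U|$ whenever $U$ is holomorphic on a polydisc of fixed small radius about $z_0\in B_1$. Take $U$ to be $(z-z_0)^\alpha/\alpha!$ times a unit vector. This bounds the coefficient of $\partial^\alpha$ in $a_j$ by
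$$C^jj^{jd}/\alpha!\le C_1^jj^{jd-|\alpha|}.$$
Now apply Lemma 5, using $j^{jd-|\alpha|}\mu^{|\alpha|}\le j^j\mu^{j(d-1)}$ for $|\alpha|\le j(d-1)$. ∎

### 2.4 Analyticity

The binomial formula $Q_2^ka=\sum_j\binom kja_jQ_1^{k-j}$ and (4) give
$$PQ^ku=Q^kf-\sum_{j=1}^k\binom kjW'^*a_jWQ^{k-j}u .$$
Fix $n\ge1$. Put $\mu=Bn$ and $E=\max_{0\le k\le n}\mu^{-kd}\|WQ^ku\|$, where $B$ is a large constant independent of $n$.

Since $f$ is analytic, $\mu^{-kd}\|Q^kf\|\le C_f$ for $k\le n$. For $1\le k\le n$, Lemma 6 and $\binom kj\le(ek/j)^j$ yield
$$\mu^{-kd}\|PQ^ku\|_{X,-m'}\le C_f+E\sum_{j\ge1}(eC/B)^j .$$
For every $\eta>0$, interpolation gives
$$\mu^{-kd}\|Q^ku\|_{H^{-1}}\le\mu^{-kd}\big(\eta\|Q^ku\|+C_\eta\|Q^{k-1}u\|\big)\le(\eta+C_\eta B^{-d})E .$$
Insert both bounds in (2). Choosing $\eta$ small and then $B$ large, we get $E\le\|Wu\|+CC_f+E/2$. So $E$ is bounded independently of $n$.

Lemma 5, with $R=Q$ and $j=n=|\alpha|$, now gives $\|\partial^\alpha u\|_{B_1}\le C^{n+1}(Bn)^n$. Hence $u$ is analytic. ∎

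## 3. Proof of Theorem 2

We solve the equation with a wave packet of frequency $\lambda$ as its source. If $L$ is GAH, the solution is exponentially small at frequencies much larger than $\lambda$. If (3) fails, the flow carries the packet to such frequencies, and a Carleman estimate transports this smallness back to the source. The argument is motivated by the propagation of analytic singularities along leaves [GSS], but does not use that theorem.

Assume that $L$ is GAH and that (3) fails. Let $n=\dim M$.

### 3.1 A uniform consequence of GAH

Hörmander's theorem applies to $L$ and $L^*$. So $L$, with its maximal domain, is Fredholm on $L^2$. Polynomials on $\mathbb R^D$ restrict to a dense subspace of $L^2(M)$, so some finite-dimensional space of polynomials complements the range of $L$. We obtain a bounded projection $\Pi$ onto that space and an operator $G$, bounded on every $H^s$ with $s\ge0$, such that
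$$LG=1-\Pi .$$

Let $\mathcal B$ be the Banach space of bounded holomorphic functions on a ball of $\mathbb C^D$ containing $M$. For $j\ge1$, consider the set of $f\in\mathcal B$ such that $\|\partial^\alpha Gf\|_{B_1}\le j^{|\alpha|+1}\alpha!$ for all $\alpha$, in every chart of a fixed finite atlas. These sets are closed, convex and symmetric, and they cover $\mathcal B$ because $L$ is GAH. By Baire's theorem one of them contains a ball about $0$. Thus $Gf$ extends holomorphically to a fixed neighbourhood of $M$ in its complexification $M^{\mathbb C}\subset\mathbb C^D$, and is bounded there by $C\|f\|_{\mathcal B}$.

For $y_0\in M$, a unit vector $\zeta\in\mathbb R^D$ and $\lambda\ge1$, put
$$f(y)=\exp\big(i\lambda\zeta\cdot(y-y_0)-\lambda(y-y_0)^2\big),\qquad u=Gf.$$
Then $\|f\|_{\mathcal B}\le e^{C\lambda}$, and each derivative of $u$ is polynomially bounded in $\lambda$ on $M$. Apply the two-constants theorem in each chart, on half-discs whose diameters are real. It gives, on a fixed neighbourhood of $M$ in $M^{\mathbb C}$,
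$$|u(y)|\le C\lambda^Ce^{K\lambda|\mathrm{Im}\,y|}.\tag{6}$$
Here **$K$ is independent of $y_0$, $\zeta$ and $\lambda$.** By Cauchy's inequalities on discs of radius comparable to $1/\lambda$, the first derivatives of $u$ satisfy (6) with the same $K$.

### 3.2 A long flow box

Let $\Lambda>1$ be large. Since (3) fails, there are $y_0\in N$, a unit covector $\xi_0\in V^\perp_{y_0}$ and a time $T$ such that $\xi_T=\widehat\Phi_T\xi_0$ has norm greater than $\Lambda$. We extend covectors on $N$ by zero on the $\partial_{x_i}$ and measure them in $T^*M$. Changing the sign of $V$ if necessary, we may assume $T>0$.

We may also assume that
$$\Phi_\theta(y_0)\ne y_0\quad\text{for }0<\theta\le T.\tag{7}$$
Indeed, the admissible points $y_0$ for this $T$ form an open set. If none of them satisfies (7), the least period is a finite lower semicontinuous function on that set, so it has a point of continuity $y_0$. The first return map to a small transversal at $y_0$ is then the identity. Hence the lifted flow is the identity on $V^\perp_{y_0}$ after one period. Replace $T$ by its residue modulo that period, which is nonzero because $\Lambda>1$.

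For $\Lambda$ large there is $e\in T_{\Phi_Ty_0}N$ with
$$\xi_T(e)=1,\qquad K|e|<\tfrac12 .$$
Choose an analytic transversal $\iota(t)$ to $V$ with $\iota(0)=\Phi_Ty_0$ and $\partial_{t_1}\iota(0)=e$. Pull everything back by the local diffeomorphism
$$\Psi(z)=(\Phi_{\theta-T}\iota(t),x),\qquad z=(\theta,x,t),$$
defined on the box $-2\delta\le\theta\le T+2\delta$, $|x|\le2\delta$, $|t_h|\le2\delta$, with $\delta$ small. In these coordinates $V=\partial_\theta$ and $\xi_0=\tau\cdot dt$ with $\tau_1=1$.

Take $\zeta\in T_{y_0}M$ dual to $\xi_0$. From now on, constants may depend on all these choices, but not on $\lambda$. By (7), $\Psi^{-1}(y_0)=\{0\}$ for small $\delta$. Therefore
$$|f(z)|\le e^{-c\lambda|z|^2},\qquad f(z)=\exp\big(i\lambda\tau\cdot t-\lambda B(z)+O(\lambda|z|^3)\big),\tag{8}$$
where $B$ is a complex quadratic form with positive definite real part.

Since $K|e|<1/2$, estimate (6) gives, for small $\delta$ and small $|\mathrm{Im}\,t_1|$,
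$$|\partial^\alpha u|\le C\lambda^Ce^{\lambda|\mathrm{Im}\,t_1|/2}\qquad(\theta\ge T,\ |\alpha|\le1).\tag{9}$$
Here all variables other than $t_1$ are real.

Let $Z$ denote the system $\partial_\theta,\ \partial_{x_i},\ x_i\partial_{t_h}$. It generates the module $\mathcal M$ of fields whose $\partial_t$-components vanish on $x=0$. The $X_j$ lie in $\mathcal M$. For small $\delta$ they also generate it, because their $O(|x|^2)$ errors are combinations of the fields $Z$ with coefficients $O(|x|)$.

To use Fourier series, we make $t_1$ periodic. Below, "Gevrey" means Gevrey of order $4/3$. Compose all coefficients with a Gevrey map $\mathbb R/2\pi\mathbb Z\to(-2\delta,2\delta)$ in the variable $t_1$, equal to the identity for $|t_1|\le\delta$. This leaves $L$ unchanged for $|t_1|\le\delta$. It preserves both the form of the $X_j$ modulo $O(|x|^2)$ and the fact that they generate $\mathcal M$.

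Call the resulting open domain $\Omega$. Norms and adjoints on $\Omega$ refer to Lebesgue measure.

### 3.3 A Carleman estimate

**Lemma 7.** *Fix a compact subset of $\Omega$. There is $\kappa>0$ such that, with $\psi=(e^{\kappa\theta}-1)/\kappa$,*
$$\sum_{|I|\le2}s^{3/2-|I|}\|e^{s\psi}Z^IU\|\le C\|e^{s\psi}LU\|$$
*for all large $s$ and all smooth $U$ supported in that subset.*

*Proof.* We use the classical convexification argument. Put
$$H=\sum(X_j\theta)X_j,\qquad \beta=H\theta,\qquad\phi=se^{\kappa\theta},\qquad L_1=\sum X_j^*X_j.$$
The form of the $X_j$ gives $H=\partial_\theta+O(|x|^2)$. Hence $\beta\ge1/2$ for small $\delta$, and $[X_j,H]\in\mathcal M$.

We have $e^{s\psi}L_1e^{-s\psi}=S+A$, where
$$S=L_1-\beta\phi^2,\qquad A=2\phi H+\mathrm{div}(\phi H)$$
are symmetric and antisymmetric respectively. Let $v=e^{s\psi}U$ and $|Xv|^2=\sum|X_jv|^2$. In the next estimates, $C$ is independent of $\kappa$ and $s$.

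The commutator $[X_j,A]$ equals $2\kappa\phi(X_j\theta)H+2\phi[X_j,H]+X_j(\mathrm{div}(\phi H))$. Its first term contributes the nonnegative quantity $4\kappa\int\phi|Hv|^2$ to
$$2\mathrm{Re}(L_1v,Av)=2\mathrm{Re}\sum(X_jv,[X_j,A]v)\ge-C\!\int\phi|Xv|^2-C_\kappa\!\int\phi|v|^2 .$$
Next,
$$-2\mathrm{Re}(\beta\phi^2v,Av)=\int(4\kappa\beta^2+2H\beta)\phi^3|v|^2\ge(\kappa-C)\int\phi^3|v|^2 .$$
Integrating by parts in $(Sv,\phi v)$ gives
$$\int\phi|Xv|^2\le2\|Sv\|\,\|\phi v\|+C\!\int\phi^3|v|^2+C_\kappa\!\int\phi|v|^2 .$$
Combine these with $\|(S+A)v\|^2\ge\|Sv\|^2+2\mathrm{Re}(Sv,Av)$ to obtain
$$\|(S+A)v\|^2\ge\int\phi|Xv|^2+\int\big((\kappa-C)\phi^3-C\phi^2-C_\kappa\phi\big)|v|^2 .$$
Fix $\kappa>C+1$. For large $s$ it follows that
$$s^{3/2}\|v\|+s^{1/2}\|Xv\|\le C\|(S+A)v\|.$$
Consequently $\|L_1v\|\le Cs^{1/2}\|(S+A)v\|$. The Rothschild–Stein estimate gives the same bound for $\|X_iX_jv\|$.

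Undo the conjugation and express the fields $Z$ through the $X_j$. This proves the lemma with $L_1$ in place of $L$. Finally, $L+L_1$ is a combination of the $X_j$ and $1$, so it is absorbed for large $s$. ∎

### 3.4 Localisation near the leaf

Fix $\sigma>0$. Put $s=\sigma\sqrt\lambda$ and $\|v\|_\sigma=\|e^{s\psi}v\|$. The weight is at most $e^{C\sqrt\lambda}$. So terms of size $O(e^{-c\lambda^{2/3}})$, which we call *negligible*, remain negligible in this norm.

We use three localisers.

- A Gevrey cutoff $\chi=\chi_0(\theta)\chi_1(x,t)$. Here $\chi_0=1$ on $[-\delta/2,T]$ and is supported in $(-\delta,T+\delta)$, while $\chi_1=1$ near $0$ and is supported in $|x|,|t|<\delta$.
- The factor $\gamma=e^{-\lambda^{2/3}\omega}$. Here $\omega=|x|^2+|t|^2$, made periodic in $t_1$ as above.
- The Fourier multiplier $Fe^{i\eta t_1}=e^{-\lambda^{2/3}g(\eta/\lambda)}e^{i\eta t_1}$. Here $g=1$ on $(-\infty,3/4]$, $g=0$ on $[7/8,\infty)$, and $g$ is linear in between.

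The operator $F$ is a self-adjoint contraction. It commutes with the fields $Z$ and with functions of $(\theta,x)$.

Set $U=F(\gamma\chi u)$. This function is smooth, is supported in a fixed compact subset of $\Omega$, and does not depend on $\sigma$.

**Lemma 8.** *For each fixed $\sigma>0$ and all large $\lambda$,*
$$\|U\|_\sigma\le C\lambda^{-3/4-n/4},\qquad\|LU-F(\gamma\chi f)\|_\sigma\le C\lambda^{-1/12-n/4}.$$

*Proof.* We have $LU=F(\gamma\chi f)+E+RU$, where
$$E=F\big(\gamma[L,\chi]u-\gamma\chi\Pi f\big),\qquad R=L-F\gamma L\gamma^{-1}F^{-1}.$$

*Step 1: $\|E\|_\sigma=O(\lambda^{-\infty})$.* Terms containing a derivative of $\chi_1$ are negligible because of the factor $\gamma$. On terms supported in $\theta\le-\delta/2$, the weight is at most $e^{-c\sqrt\lambda}$.

Every remaining term has the form $F(p\gamma v)$, where $p$ is a fixed Gevrey function supported in $|t_1|<\delta$. Either $v=\Pi f$, or $v=\partial^\alpha u$ with $|\alpha|\le1$ and $p$ is supported in $\theta\ge T$. In both cases $v$ satisfies the bound in (9) near the support of $p$. For $\Pi f$ this holds because it stays bounded in a fixed finite-dimensional space of polynomials.

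Let $k=\lfloor\lambda^{2/3}\rfloor$ and $1\le j\le k$. On complex $t_1$-discs of radius $2j/\lambda$ with real centres, the Gaussian $\gamma$ is bounded by $e^4$. Cauchy's inequality on these discs and the Gevrey bounds give
$$|\partial_{t_1}^j(\gamma v)|\le C\lambda^C(\lambda/2)^j,\qquad|\partial_{t_1}^jp|\le C^{j+1}j^{4j/3}\le C(C\lambda^{8/9})^j .$$
Hence
$$|\partial_{t_1}^k(p\gamma v)|\le C\lambda^C(\lambda/2+C\lambda^{8/9})^k.$$
The part of $p\gamma v$ with frequencies $\eta\ge3\lambda/4$ therefore has norm at most $C\lambda^C(2/3+o(1))^k$, which is negligible. On the other frequencies $F=e^{-\lambda^{2/3}}$. This proves Step 1.

*Step 2: the term $RU$.* A Gevrey coefficient $p$ has Fourier coefficients in $t_1$ satisfying $|\hat p(j)|\le Ce^{-c|j|^{3/4}}$, uniformly in the other variables. Also
$$\lambda^{2/3}\big|g((\eta+j)/\lambda)-g(\eta/\lambda)\big|\le\min\big(8\lambda^{-1/3}|j|,\ 4|j|^{2/3}\big).$$
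By Young's inequality, as operators on $L^2(dt_1)$,
$$\|FpF^{-1}-p\|\le C\lambda^{-1/3}\sum_j|j|e^{4|j|^{2/3}-c|j|^{3/4}}\le C\lambda^{-1/3}.\tag{10}$$

Write $L=\sum_{|I|\le2}p_IZ^I$. We have $\gamma X_j\gamma^{-1}=X_j+\lambda^{2/3}X_j\omega$, and $X_j\omega$ vanishes on $x=0$. So $\gamma L\gamma^{-1}-L$ is a sum of terms
$$\lambda^{2/3}p\,x_iZ^I\ \ (|I|\le1),\qquad\lambda^{4/3}p\,x_ix_{i'},\qquad\lambda^{2/3}p,$$
with fixed Gevrey coefficients $p$.

On frequencies $\eta\ge3\lambda/4$ we have $\lambda|x|\le\frac43|x||\eta|$. The other frequencies of $Z^IU$ are negligible, because the derivatives of $\gamma\chi u$ are polynomially bounded. Thus, for $j+|I|\le2$,
$$\lambda^j\big\||x|^jZ^IU\big\|_\sigma\le C\sum_{|J|\le2}\|Z^JU\|_\sigma+O(\lambda^{-\infty}).$$
Together with (10) and Lemma 7, this gives
$$\begin{aligned}\|RU\|_\sigma&\le C\lambda^{-1/3}\sum_{|I|\le2}\|Z^IU\|_\sigma+C\lambda^{2/3}\|U\|_\sigma+O(\lambda^{-\infty})\\&\le C\lambda^{-1/12}\|LU\|_\sigma+O(\lambda^{-\infty}).\end{aligned}$$

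*Step 3: absorption.* By (8), $\|F(\gamma\chi f)\|_\sigma\le\|\chi f\|_\sigma\le C\lambda^{-n/4}$. Absorbing $RU$ gives $\|LU\|_\sigma\le C\lambda^{-n/4}$. The first assertion now follows from Lemma 7, and the second from Steps 1 and 2. ∎

### 3.5 The contradiction

Put $\mu=(\sum_k\xi_0(Y_k)^2)^{1/2}>0$ and $\nu=\sqrt{l\mu}$. The function
$$w_0(\theta,x,t)=\exp\big(\nu\theta-\mu|x|^2/2-|t|^2\big)$$
solves $(\partial_\theta^2+\Delta_x-\mu^2|x|^2)w_0=0$. Define
$$w=\chi\,e^{i\lambda\tau\cdot t}w_0(\sqrt\lambda z),\qquad\rho=\max\big(e^{2\nu\sqrt\lambda\,\psi},\,e^{\nu\sqrt\lambda\,\psi/2}\big).$$
Lemma 8, applied with $\sigma=2\nu$ and with $\sigma=\nu/2$, holds with the weight $\rho$. Since $\psi\ge\theta$,
$$w_0(\sqrt\lambda z)/\rho\le\exp\big(-c\sqrt\lambda|\theta|-c\lambda(|x|^2+|t|^2)\big).\tag{11}$$

In the variable $\tilde z=\sqrt\lambda z$, the operator $\lambda^{-1/2}e^{-i\lambda\tau\cdot t}X_je^{i\lambda\tau\cdot t}$ equals the corresponding member of the list
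$$\partial_{\tilde\theta},\qquad\partial_{\tilde x_i},\qquad \sqrt{-1}\,\tilde x_i\,\xi_0(Y_k),\qquad0,$$
plus $\lambda^{-1/2}$ times a first order operator. The coefficients of that operator, and their derivatives, are polynomially bounded in $\tilde z$ uniformly in $\lambda$. The squares of the listed operators add up to the operator that annihilates $w_0$.

The adjoint $L^*$ has the same form as $L$. By (11), terms containing derivatives of $\chi$ contribute $O(\lambda^{-\infty})$ after division by $\rho$. Hence
$$\|w/\rho\|\le C\lambda^{-n/4},\qquad\|(L^*w)/\rho\|\le C\lambda^{1/2-n/4}.$$
The symbol of $1-F$ is at most $8|\eta/\lambda-1|$, and $\tau_1=1$. So we also have
$$\|((1-F)w)/\rho\|\le C\lambda^{-1/2-n/4}.$$

These estimates and Lemma 8 give
$$\begin{aligned}(\gamma\chi f,w)&=(U,L^*w)-\big(LU-F(\gamma\chi f),w\big)+\big(\gamma\chi f,(1-F)w\big)\\&=O(\lambda^{-1/12-n/2}).\end{aligned}$$
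On the other hand, (8) and dominated convergence give
$$\lambda^{n/2}(\gamma\chi f,w)\longrightarrow\int_{\mathbb R^n}e^{-B(z)}w_0(z)\,dz .$$
The limit is a Gaussian integral whose quadratic form has positive definite real part, so it is nonzero. This contradiction proves Theorem 2. ∎

## 4. Applications

### 4.1 Isometric flows

Suppose that $hV$ preserves an analytic metric on $N$, for some analytic function $h>0$. Let $q$ be the dual quadratic form, and let $\sigma_V$ be the symbol of $V$.

From $\{q,h\sigma_V\}=0$ we see that $\{q,\sigma_V\}$ is a multiple of $\sigma_V$. The symbol $q$ Poisson-commutes with the symbol of $\partial_x$. Its bracket with the symbol of $\sin x\,Y_k$ is $\sin x$ times a quadratic form on $T^*N$. This has the form required in (Q), because $V$ and the $Y_k$ span $TN$. Finally, $q>0$ on $\Sigma$. So (Q) holds and $L_V$ is GAH.

For example, let $V$ generate $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{i\alpha\theta}z_2)$ on $S^3$, with $\alpha$ irrational, and let the $Y_k$ be any analytic frame. Then $L_V$ is GAH on $\mathbb T\times S^3$.

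In this example, consider any vector field whose lifted flow preserves $\Sigma$. This includes the fields that commute with $L_V$, and those whose brackets with the $X_j$ are combinations of the $X_j$. Its symbol is constant along the leaves of $\Sigma$. Over the closed orbit $z_2=0$, that symbol is a linear form on the plane $V^\perp$ invariant under an irrational rotation, so it vanishes. Thus no family of such vector fields is elliptic on $\Sigma$, and symbols of higher degree are needed in (Q).

### 4.2 Proof of Corollary 3

**(a)** Condition (Q) implies GAH by Theorem 1.

Suppose that $L_V$ is GAH. Let $g$ be the return map of a small transversal disc at a point $y$. By (3), the derivatives of the iterates of $g$ are uniformly bounded wherever they are defined. Since $g(y)=y$, all iterates are defined on one smaller disc and map it into a fixed compact part of the transversal. Every point of that disc is periodic. By Baire's theorem and analyticity, $g$ has finite order. So the periods are bounded near $y$, and hence on $N$ by compactness.

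Now suppose that the periods are bounded. Each germ $g$ then has finite order $k$, and the time of the $k$-th return defines an analytic function near $y$. It equals the least period on a dense open set, since $g^j\ne\mathrm{id}$ for $0<j<k$ and $g$ is analytic. These local functions therefore glue to a positive, flow-invariant analytic function $h$ with $\Phi_{h(y)}(y)=y$. The field $hV$ generates an analytic circle action. Averaging a metric over this action and applying §4.1 gives (Q).

**(b)** The operator is $L_V$ with $N=\mathbb T^2$, $V=\partial_\theta+b\partial_t$ and $Y_1=\partial_t$. If a nowhere vanishing analytic field $h(\theta,t)\partial_t$ commutes with $V$, then its symbol satisfies (Q).

An analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation (Herman–Yoccoz [Y]). It therefore preserves a nowhere vanishing analytic vector field. Transporting that field by the flow gives the required $h\partial_t$.

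Now let the rotation number be rational. If $g^k=\mathrm{id}$, part (a) applies. Otherwise $g^k$ has a finite nonempty set of fixed points, and its iterates shrink some interval to a point. This contradicts (3), so $L$ is not GAH, and (Q) fails by Theorem 1.

Finally let $b=\alpha+\sin t$. If $|\alpha|>1$, take $h=b$. If $|\alpha|\le1$, then $g$ has a fixed point and is not the identity. ∎

### 4.3 Proof of Theorem 4

We use Thurston's analytic flow with closed orbits of unbounded length, described by Sullivan [S]. We reparametrise it so that its lift to $V^\perp$ also has only closed orbits.

Give $\mathbb R^3$ the Heisenberg product
$$(a,b,c)(a',b',c')=\big(a+a',\ b+b',\ c+c'+\tfrac12(ab'-ba')\big).$$
Let $\mathcal N$ be its compact quotient on the left by $\mathbb Z\times\mathbb Z\times\frac12\mathbb Z$. The fields
$$E_1=\partial_a-\tfrac b2\partial_c,\qquad E_2=\partial_b+\tfrac a2\partial_c,\qquad E_3=\partial_c$$
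descend to a frame on $\mathcal N$. On $N=\mathcal N\times\mathbb T_\varphi\times\mathbb T_s$, put
$$\varepsilon=1-\cos s,\qquad V=\varepsilon(\cos\varphi\,E_1+\sin\varphi\,E_2)+\varepsilon^2\partial_\varphi-\tfrac12E_3 .$$
This field is analytic and nowhere zero.

**Every orbit in $V^\perp$ is closed.** The variable $s$ is constant along the flow. Where $\varepsilon>0$, an orbit satisfies
$$\dot\varphi=\varepsilon^2,\qquad a+ib=\zeta_*-i\varepsilon^{-1}e^{i\varphi}$$
for some constant $\zeta_*$. Therefore
$$\dot c=\tfrac12(a\dot b-b\dot a)-\tfrac12=\tfrac\varepsilon2\,\mathrm{Im}(\bar\zeta_*e^{i\varphi}).$$
The right side has mean zero, so the orbit closes at time $h=2\pi/\varepsilon^2$. Differentiating $\Phi_{h(y)}(y)=y$ gives $d\Phi_h=\mathrm{Id}-V\otimes dh$. Hence $\widehat\Phi_h$ is the identity on $V^\perp_y$.

Along $s=0$, the field $V+\frac12E_3$ vanishes to second order. So the flow of $V$ and its differential agree there with those of $-\frac12E_3$, whose flow has period $1$.

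**Condition (3) fails.** On $\{\varepsilon>0\}$, consider the well-defined one-form
$$\vartheta=d\Big(a-\frac{\sin\varphi}\varepsilon\Big)=da-\frac{\cos\varphi}{\varepsilon}\,d\varphi+\frac{\sin s\,\sin\varphi}{\varepsilon^2}\,ds .$$
It is closed and annihilates $V$, so it is invariant under the flow. For small $s\neq0$, its norm is comparable to $s^{-2}$ at $\varphi=0$ and to $|s|^{-3}$ at $\varphi=\pi/2$. Each orbit passes through both values of $\varphi$, and the ratio of these norms is unbounded as $s\to0$.

**The example in dimension six.** On $\mathbb T_x\times N$ take
$$L=\partial_x^2+V^2+\sin^2x\,\big(E_1^2+E_2^2+E_3^2+\partial_\varphi^2+\partial_s^2\big).$$
The fields span where $\sin x\ne0$. Where $\sin x=0$, their brackets with $\partial_x$ supply the missing directions. The characteristic set is
$$\Sigma=\{\sin x=0,\ \xi_x=0,\ \sigma_V=0\},$$
which consists of two copies of the hypersurface $V^\perp\setminus0$ of $T^*N\setminus0$.

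The kernel of the symplectic form on $\Sigma$ is spanned by the Hamilton field of $\sigma_V$. So the leaves are the orbits of $\widehat\Phi$. They are circles, and they are nowhere tangent to the fibres because $V\neq0$. Since (3) fails, Theorem 2 shows that $L$ is not GAH.

**The examples on tori.** Let $n\ge9$. Embed $\mathcal N$ analytically in a ball of $\mathbb T^{n-2}$, by Whitney's theorem and analytic approximation. Its normal bundle is stably trivial and has rank $n-5>3$, so it is trivial. Thus $N\subset\mathbb T^n$ has an analytic product neighbourhood $N\times\{|x|<\epsilon\}$, with $x\in\mathbb R^{n-5}$.

Let $\mathcal I$ be the ideal sheaf of $N$, and let the $Y_k$ be the five frame fields above. We use Cartan's Theorems A and B [Ca]: a coherent analytic sheaf on a real analytic manifold is generated by global sections and has no higher cohomology.

By Theorem B, there are analytic fields on $\mathbb T^n$ congruent modulo $\mathcal I^2$ to $V$, the $\partial_{x_i}$ and the $x_iY_k$. By Theorem A and compactness, finitely many global analytic functions have common zero set $N$. Let $h_0$ be the sum of their squares. Add to our list the fields $h_0\partial_1,\dots,h_0\partial_n$, which are $O(|x|^2)$.

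The resulting fields span off $N$, and together with their first brackets they span on $N$. The system contains the flow $(N,V)$, and its characteristic set is $\{x=0,\ \xi_x=0,\ \sigma_V=0\}$. Properties 1–4 follow as in dimension six. ∎
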